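\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\pls}{\textup{\textsf{PLS}}}
\newcommand{\lopt}{\textup{\textsc{LocalOpt}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\operatorname{poly}}

\title{On the PLS-Completeness of 2-Opt for the Euclidean\\ Traveling Salesman Problem in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-Opt algorithm shortens a traveling salesman tour by exchanging at most $k$ edges at a time.
Finding a tour that it cannot improve is known to be \pls-complete for $k\ge 15$, provided that the edge weights may form an arbitrary metric (Heimann, Hoang, and Hougardy, 2026).
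We prove \pls-completeness for every $k\ge 2$ when the cities are points in $\R^{12}$ with Euclidean distances.
Thus the simplest tour improvement heuristic is \pls-complete on geometric instances of fixed dimension.
This addresses two questions of Englert, R\"oglin, and V\"ocking, one on 2-Opt and one on Euclidean instances.
\end{abstract}

\section{Introduction}

The Euclidean Traveling Salesman Problem (TSP) asks for a shortest closed tour through given points in $\R^d$.
The $k$-Opt algorithm exchanges at most $k$ edges of a tour for as long as this makes the tour shorter.
Its most basic case, 2-Opt, goes back to the 1950s~\cite{Cro58}.
We write TSP/$k$-Opt for the problem of finding, by any method, a tour that $k$-Opt cannot improve.

Johnson, Papadimitriou, and Yannakakis~\cite{JPY88} defined the class \pls{} to study such problems.
A polynomial time algorithm for one \pls-complete problem would find local optima for all problems in the class.
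Krentel~\cite{Kre89} gave a \pls-reduction to TSP/$k$-Opt for a very large constant $k$, and Papadimitriou~\cite{Pap92} proved completeness for a variant of the Lin--Kernighan heuristic.
Heimann, Hoang, and Hougardy~\cite{HHH26a} pointed out a gap in Krentel's argument and proved \pls-completeness for $k\ge 15$.
The same authors showed that $k$-Opt can need exponentially many steps under every pivot rule, for $k\ge3$~\cite{HHH24,HHH25} and recently for $k=2$~\cite{HHH26b}.
These lower bounds do not prevent some other algorithm from finding a 2-optimal tour quickly.

All of these constructions choose the edge weights freely.
For points in the plane, Englert, R\"oglin, and V\"ocking~\cite{ERV14} found exponentially long runs of 2-Opt under a particular pivot rule.
They asked whether 2-Opt is \pls-complete, and whether Krentel's construction can be made Euclidean.
\pls-completeness is known for some Euclidean clustering problems~\cite{Bra17,MMRS24}, but there the dimension grows with the instance.
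In fixed dimension the TSP is much more structured, and it has a polynomial time approximation scheme~\cite{Aro98}.
We show that its local optima are nevertheless as hard to find as those of any problem in \pls.

\begin{theorem}\label{thm:main}
For all fixed $d\ge 12$ and $k\ge 2$, Euclidean TSP/$k$-Opt in $\R^d$ is \pls-complete.
\end{theorem}

The theorem holds for exact distances and for distances rounded to integers, and hence also for the metric TSP.
The hardness applies to every heuristic whose output is guaranteed to be 2-optimal.

Our reduction is described in Section~\ref{sec:reduction}.
It has to deal with three obstacles.
First, the gadgets are joined by long chains of points, called wires, and changes must be able to travel along a wire in both directions at almost no cost.
Our wires therefore carry a second, much weaker signal that steers the first (Section~\ref{sec:stable}).
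Second, in fixed dimension we cannot give large weights to unwanted edges, which is how~\cite{HHH26a} excludes unwanted local optima.
Instead we place the gadgets on a sphere and let the wires run almost radially outward.
The outermost break in a wire then always allows an improving move (Section~\ref{sec:wires}).
Third, a 2-Opt move reverses part of the tour, and this changes which moves are available elsewhere.
We insert a gadget that works for every orientation of the tour, and use it to keep all other gadgets switchable (Section~\ref{sec:tours}).
Section~\ref{sec:complete} combines these parts.

Some ingredients have precedents.
The observation that two long edges cannot leave a small cluster in similar directions is due to Chandra, Karloff, and Tovey~\cite{CKT99}.
Enforcing circuits by exponentially separated penalties goes back to~\cite{JPY88,Kre89}; see~\cite{ST25} for purely lexicographic penalties.
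Using a separate test circuit for each bit of the objective is inspired by Skopalik and V\"ocking~\cite{SV08}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Local search problems and the class \pls}

A local search problem is in \pls{} if in polynomial time one can compute some solution, evaluate the integer objective, and find a better neighbor of a solution whenever there is one.
A \emph{\pls-reduction} maps instances forward and solutions backward in polynomial time, so that local optima are mapped to local optima.

We reduce from the circuit form of a generic problem in \pls, called \lopt, which is \pls-complete~\cite{JPY88}.
An instance consists of circuits $S\colon\{0,1\}^n\to\{0,1\}^n$ and $V\colon\{0,1\}^n\to\{0,1\}^m$.
We read $V(x)$ as a binary number with most significant bit $V_1(x)$.
A solution is a string $x$ with $V(S(x))\le V(x)$.
Throughout, $\poly$ denotes a polynomial in the size of this instance.

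\subsection{Euclidean TSP/$k$-Opt}

An instance is a finite subset of $\Z^d$, and $|uv|$ is the distance between $u$ and $v$.
A \emph{$k$-swap} turns a tour into another tour by replacing at most $k$ edges.
Its \emph{gain} is the decrease in length.
For fixed $k$, a gain is a signed sum of at most $2k$ square roots of integers.
If it is nonzero, then the product of its conjugates is a nonzero integer, so the logarithm of its absolute value is polynomially bounded.
Rounding all distances to polynomially many bits thus keeps improving $k$-swaps improving, which puts the problem in \pls.

We always regard a tour as oriented.
If $u\to u'$ and $v\to v'$ are tour edges without a common endpoint, then replacing them by $uv$ and $u'v'$ is a 2-swap.
We call it \emph{the swap of these two edges}.

\subsection{Detours}

For points $u,w\ne c$, let $\Delta(u,c,w)=|uc|+|cw|-|uw|$.

\begin{lemma}\label{lem:detour}
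Let $p=|uc|$ and $q=|cw|$, and let $\theta$ be the angle of the triangle $ucw$ at $c$.
\begin{enumerate}[(a)]
\item $\Delta(u,c,w)\ge(1+\cos\theta)\,pq/(p+q)$.
\item $\Delta(u,c,w)\ge A^2/D^3$, where $A$ is the area and $D$ the longest side of the triangle.
\item If $c$ is on the unit sphere, $u$ and $w$ are in the unit ball, and $p,q\ge\sigma$, then $\Delta(u,c,w)=\Omega(\sigma^3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from $(p+q)^2-|uw|^2=2pq(1+\cos\theta)$.
Part (b) follows from (a) and $1+\cos\theta\ge\frac12\sin^2\theta$.
In (c), each of $u-c$ and $w-c$ makes an angle with $-c$ whose cosine is at least $\sigma/2$.
Hence $\theta\le\pi-\sigma$, and (a) applies.
\end{proof}

The triangle inequality gives the following.

\begin{observation}\label{obs:cluster}
Let $C$ be a set of points within distance $\rho$ of $c$.
Suppose that two tour edges both leave $C$ or both enter $C$, and let $u,w$ be their endpoints outside $C$.
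Then the swap of these edges has gain at least $\Delta(u,c,w)-4\rho$.
\end{observation}

\section{The main reduction}\label{sec:reduction}

We first translate $(S,V)$ into a system of Boolean variables, called a network.
We lay the network out in $\R^3$ as a set of points, called the skeleton.
Finally we replace most skeleton points by four nearby points in $\R^{12}$, whose exact positions encode the objective.

\subsection{Networks}\label{sec:networks}

A \emph{network} consists of gadgets, wires, and terms.
There are two kinds of \emph{gadgets}.
A \emph{junction} has four \emph{tips} $b,p,q,g$, and a \emph{link} has four tips $b,c,a,g$.
The tips other than $g$ are \emph{core tips}, and the core tips other than $a$ are \emph{ports}.
A \emph{wire} is a sequence of at least two \emph{cells}.
Its first and last cells are tips, and every tip belongs to exactly one wire.

Each gadget has one bit.
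A junction \emph{selects} $p$ if its bit is $1$, and $q$ otherwise.
Each cell has a left and a right side, a \emph{main bit}, and one \emph{side bit} for each side.
To either side, a cell \emph{shows} its main bit and the side bit of that side.
The outer side of a tip faces its gadget.

A \emph{term} is a $\{0,1\}$-valued function of one of the following forms, where $[\,\cdot\,]$ denotes an indicator.
\begin{enumerate}[(T1)]
\item A function of what two consecutive cells show to each other.
\item $[\kappa\ne\kappa']$, where $\kappa,\kappa'$ are the side bits of a cell.
\item A function of the bit of a gadget and of what one port shows to the gadget.
\item A function of the bit of a junction and of what $b$ and the selected port show to it.
\end{enumerate}
The terms are linearly ordered.
Wires that end in a tip $a$ or $g$ occur in no term.

A \emph{move} flips the bit of a gadget, or flips a side bit, or flips the main bit of a cell and exchanges its side bits.
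An assignment of all bits is \emph{stable} if no move decreases the first term that it changes.

A \emph{typing} labels each tip \emph{in} or \emph{out} such that
\begin{enumerate}[(O1)]
\item the two tips of a wire have different types,
\item every gadget has two tips of each type, and
\item the tips $a$ and $b$ of a link have different types.
\end{enumerate}
The network is \emph{tied} if in every typing the ports $p$ and $q$ of every junction have different types.

\subsection{The network of an instance}\label{sec:instance}

\paragraph{The circuit.}
We start with an acyclic circuit of polynomial size in which each gate is incident with at most three arcs.
Arcs may be negated, and fan-out is provided by AND gates with one input.
Gates and arcs are either \emph{strong} or \emph{weak}.
Strong gates are AND gates.
Roughly speaking, a strong part will be forced to compute its value, while a weak part can also be switched off.
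For $i\le m$ let
\[
\Phi_i(x,f_1,\dots,f_{i-1})=V_i(x)\wedge\bigwedge_{j<i}\bigl(\neg f_j\vee V_j(x)\bigr).
\]
The circuit has three parts.
\begin{enumerate}[(A)]
\item For each \emph{level} $i\le m$ there are weak gates $x^i_1,\dots,x^i_n$ without inputs, called \emph{sources}.
Each source has one \emph{positive} weak arc, at most one negated weak arc, and one strong arc that leads to part (C).
Weak AND and OR gates with unnegated weak arcs compute $\Phi_i(x^i,f_1,\dots,f_{i-1})$ from the literals $x^i_j$, $\neg x^i_j$, and $\neg f_j$.
The result enters a strong gate $f_i$, the \emph{flag}.
A strong gate $r^i_j$ computes the AND of $f_i$ and the literal $x^i_j$, which it receives from the weak circuit.
Flags are distributed by strong gates.
\item A strong circuit computes $y=S(x^*)$.
Here $x^*=r^t$ for the largest $t$ with $f_t=1$, and $x^*=0^n$ if there is no such $t$.
\item A strong circuit computes $\omega_i=f_i\vee[x^i=y]$ for every $i$.
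\end{enumerate}

\paragraph{Gadgets and wires.}
Each gate becomes a junction.
Its arcs are assigned to distinct ports such that $b$ is used.
For an OR gate, $b$ gets the outgoing arc.
Arcs are replaced as follows, where each dash is a wire between two ports:
\[
\text{strong arc: tail -- link -- head},\qquad
\text{weak arc: tail -- $C$ -- link -- $C'$ -- head}.
\]
The new junctions $C,C'$ are \emph{control junctions}.
The arc enters them at $q$ and leaves them at $p$.
The port $b$ of a control junction receives a new strong arc, which is replaced in the same way.
This arc carries $y_j$ if the junction is the first one on the positive arc of a source $x^i_j$.
For all other control junctions of level $i$ it carries $\omega_i$.

Next consider any junction $J$.
Follow the wire from its port $b$.
If this leads to the port $p$ or $q$ of a control junction, continue from the other of these two ports.
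We arrive at a port of a link.
If this port is $b$, join the tip $a$ of the link to the tip $g$ of $J$ by a new wire.
If it is $c$, do the same with the tip $g$ of the link.
No link port is reached from two junctions.
Finally, join the remaining tips in pairs arbitrarily.

\begin{lemma}\label{lem:tied}
The network is tied.
\end{lemma}
\begin{proof}
Fix a typing.
Treat the control junctions first, as their walks pass through no other junction.
By (O1), and by the claim for control junctions, the port $b$ of $J$ and the link port that we reach have different types.
By (O2) and (O3), the link tip that is wired to $J$ then has the same type as the port $b$ of $J$.
So the tips $b$ and $g$ of $J$ have different types, and by (O2) so do $p$ and $q$.
\end{proof}

\paragraph{The terms.}
The lengths of the wires are fixed in Section~\ref{sec:skeleton}, and any lengths will do here.
Along an arc, the main bits, the bit of the link, and the bits of the control junctions form a chain.
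The \emph{input} of a bit in this chain is its predecessor.
The input of the first bit is the bit of the tail, negated if the arc is.
If the tail is an OR gate, the input is instead the main bit of its selected port.
The inputs of an AND gate are the last bits of its incoming arcs.
The bits of chains, AND gates, and sources are \emph{logical}.
They are strong or weak like their arc or gate.

A logical bit $z$ has a \emph{requirement} term $z(1-\ell)$ for each of its inputs $\ell$.
A strong bit $z$ also has the \emph{wish} term $1-z$.

Every weak bit is \emph{served} by one control junction.
A control junction serves its own bit and the main bits of its wires at $p$ and $q$.
The first control junction of an arc also serves the link, and on a positive arc it serves the source.
A weak AND gate is served by the second control junction of one of its incoming arcs.
Let $\gamma(C)$ be the main bit of the port $b$ of a control junction $C$.
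The \emph{terms of $C$} are the following, in this order.
\begin{enumerate}[(i)]
\item The wish $[z\ne\gamma(C)]$, where $z$ is the bit of $C$.
\item For each of the wires at $p$ and $q$, with side bits $\kappa_1,\kappa_2,\dots$ starting from $C$, the terms
\[
[\text{this wire's port is selected and }\kappa_1\ne\gamma(C)],\quad[\kappa_2\ne\kappa_1],\quad[\kappa_3\ne\kappa_2],\quad\dots
\]
\item For every other bit $z$ served by $C$, the wish $[z\ne\kappa]$.
If $z$ is a main bit, then $\kappa$ is a side bit of its cell.
If $z$ belongs to a gadget, then $\kappa$ is the side bit shown to it by the wire from $C$.
\end{enumerate}
Each OR gate has the term $[\text{the selected port has main bit }0]$.

All these terms have one of the forms (T1)--(T4).
We order them in six groups:
\begin{enumerate}[(1)]
\item the requirements and strong wishes of part (A), without the strong arcs of the sources;
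\item those of part (B), including the distribution of $y$;
\item the terms of the control junctions that receive a bit of $y$;
\item the requirements and wishes of part (C), including the strong arcs of the sources and the distribution of the $\omega_i$;
\item the terms of the other control junctions;
\item the terms of the OR gates.
\end{enumerate}
In groups (1), (2), and (4) the bits are taken in topological order, and the wish of a strong bit directly follows its requirements.

\subsection{The skeleton}\label{sec:skeleton}

The skeleton is a set of points in $\R^3$, called \emph{sites}.
Let $\alpha>0$ be a small absolute constant, which is fixed in the proof of Lemma~\ref{lem:wires}.
Let $1/\lambda$ be a sufficiently large constant multiple of the number of gadgets, and put
\[
\sigma_3=\lambda^4,\quad\sigma_2=\lambda^{16},\quad\sigma_1=\lambda^{64},\quad\psi=\lambda^{65},\quad\tau=\psi^2,\quad\varepsilon=\psi^4 .
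\]
We take $1/\lambda$ to be an integer.
Hidden constants may depend on $\alpha$ unless we say otherwise.

\paragraph{Gadgets.}
Each gadget gets a \emph{center} on the unit sphere within $30^\circ$ of the south pole $(0,0,-1)$.
The centers are at least $2\lambda$ apart.
The \emph{axis} of a gadget is the line through its center and the origin.
The three core tips lie on the sphere at distance $\sigma_1$ from the axis and form an equilateral triangle around the center.
The tip $g$ lies on the sphere at distance $\sigma_3$ from the center.
One more site, the \emph{outlet} $h$, lies on the axis at distance $\sigma_2$ below the center, inside the ball.

A link has a further site on its axis, the \emph{shuttle} $s$, placed so that
\begin{equation}\label{eq:shuttle}
|sh|+|ab|=|as|+|ah| .
\end{equation}
Let $s$ descend from the plane of the triangle to depth $\sigma_1$.
The left side minus the right side decreases at a rate between $1$ and $2$, from about $(\sqrt3-1)\sigma_1$ to about $(\sqrt3-1-\sqrt2)\sigma_1$.
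So there is a unique solution, at depth about $\sigma_1/\sqrt3$.
All \emph{gadget sites} lie in the unit ball and are at least $10\psi$ apart.

\paragraph{Wires.}
Each wire becomes a sequence of sites, called \emph{nodes}, one for each cell.
Every tip starts a \emph{leg}, which consists of the nodes $r\,e(r)$ for $r=1,1+\varepsilon,(1+\varepsilon)^2,\dots$
The unit vector $e(r)$ is initially the position of the tip.
As a function of $\ln r$ it moves with speed at most $\tau$.

We close the wires one after another, wire $j$ at radius $R_j$, starting with $R_0=1$.
The two legs of wire $j$ keep their directions up to radius $2R_{j-1}$.
Then, first one and then the other, their directions move to those of $(\alpha,0,1)$ and $(-\alpha,0,1)$.
They stay at distance at least $3\psi$ from the directions of all other legs that have not yet ended.
A great circle arc with detours around disjoint discs gives such a route of bounded length.
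Let $r_j$ be the radius of the first nodes at which both legs have arrived.
The legs continue straight and end at the first pair of nodes $(\pm\alpha R_j/2,0,R_j/2)$ with $R_j\ge\varepsilon^{-7}r_j$.
They are joined by the \emph{roof}, which consists of the nodes
\[
R_j\cdot\bigl(\pm\alpha(1-t),\,0,\,t\bigr),\qquad t=\tfrac12+\tfrac\varepsilon2,\ \tfrac12+\tfrac{2\varepsilon}2,\ \dots,\ 1 .
\]
The node with $t=1$ is the \emph{apex}.
The nodes of wire $j$ of radius greater than $r_j$ form its \emph{kite}.
They lie on the left and right boundary of a thin rhombus whose bottom vertex is the origin.
The \emph{height} of a point is its third coordinate.

Closing a wire increases $\ln r$ by $O(1/\tau)$.
Hence there are polynomially many sites, and their norms are at most $2^{\poly}$.
Any two sites are at distance $\Omega(\varepsilon)$.

\begin{observation}\label{obs:leg}
Let $y$ be a node of a leg, and rescale so that $|y|=1$.
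\begin{enumerate}[(a)]
\item If $z$ precedes $y$ on the leg, then $|zy|\ge\varepsilon(1-\varepsilon)$, and $z-y$ makes an angle $O(\tau)$ with $-y$.
If $v$ is the next node of the leg, then $|vy|=\varepsilon(1+O(\tau))$, and $y-v$ makes an angle $O(\tau)$ with $-y$.
\item A site that is neither on this leg nor on the roof of the same wire has distance at least $\psi$ from $y$.
\end{enumerate}
\end{observation}
\begin{proof}
A node of radius $r<1$ deviates from $ry$ by at most $\tau r\ln(1/r)\le\tau(1-r)$, and $v$ deviates from $(1+\varepsilon)y$ by $O(\tau\varepsilon)$.
This gives (a).
For (b), only sites of radius within $\psi$ of $1$ matter.
On another leg, the direction of such a site differs from $y$ by at least $2\psi$.
A roof of another wire at this radius is near the north pole, while $y$ is still near the south pole.
Outlets and shuttles are at least $10\psi$ from the tip of the leg.
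\end{proof}

\subsection{Cells and prices}\label{sec:cells}

\paragraph{General position.}
We move the nodes that are not tips one at a time, each by at most $\varepsilon^8$.
Choosing from a grid of polynomial size, we give the node distance at least $\varepsilon^8/\poly$ from every line through two other sites.
There is then a number $\zeta=2^{-\poly}$ such that
\begin{equation}\label{eq:general}
\Delta(u,v,w)\ge\zeta\qquad\text{for every node $v$ and all sites $u,w\ne v$.}
\end{equation}
This is clear for $u=w$.
It follows from Lemma~\ref{lem:detour}(c) if all three are gadget sites, and from Lemma~\ref{lem:detour}(b) otherwise.

\paragraph{The base configuration.}
Write $\R^{12}=\R^3\times U_1\times U_2\times U_3$ with $U_i=\R^3$.
Color the nodes with $1,2,3$ so that consecutive nodes of a wire have different colors.
We also require three different colors on the core tips of each gadget, and on each apex and its two neighbors.
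Such a coloring exists because the legs are long.

Let $\eta$ be a sufficiently small constant times $\min\{\zeta,\varepsilon^8\}$.
Replace each node of color $i$ by a \emph{cell} of four points, the vertices of a regular tetrahedron of circumradius $\eta$ that is centered at the node and parallel to $U_i$.
Outlets and shuttles remain single points.
Move each shuttle by $O(\eta)$ along its axis so that~\eqref{eq:shuttle} holds for the new points.

The \emph{core} of a gadget consists of its three core tips, its outlet, and its shuttle if it has one.
A pair of points is \emph{relevant} if both lie in one cell, in consecutive cells of a wire, or in one core.
Let $\ell(uv)$ denote the distances in this base configuration.

\begin{observation}\label{obs:neutral}
For a relevant pair, $\ell(uv)$ depends only on the sites of $u$ and $v$.
Within a core there are numbers $\rho(\cdot)$, depending only on the site, such that $\ell(uv)=\rho(u)+\rho(v)$ whenever $u$ and $v$ belong to different sites.
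\end{observation}
\begin{proof}
The first claim holds because the spaces $U_i$ are orthogonal to each other and to $\R^3$.
For the second, give each core tip the value $\frac12\ell(ab)$, and put $\rho(h)=\ell(ah)-\frac12\ell(ab)$ and $\rho(s)=\ell(as)-\frac12\ell(ab)$.
The pair $sh$ is correct by~\eqref{eq:shuttle}, and the other pairs by symmetry.
\end{proof}

\paragraph{Prices.}
Give the terms the weights $8,16,32,\dots$, from the last to the first.
The \emph{penalty} of an assignment is the weighted sum of the terms.
A move that decreases the first term it changes lowers the penalty.
Let $M$ be the sum of all weights plus $8$.

Label the points of each cell by the pairs in $\{0,1\}^2$.
As the left end of the cell, the point $(\mu,\kappa)$ shows main bit $\mu$ and side bit $\kappa$.
As the right end, it shows $1-\mu$ and $\kappa$.
For a point $u$ of a port, let $P_t(u)$ be the weighted sum of the terms (T3) of that port when $u$ faces the gadget and the bit of the gadget is $t$.
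Each relevant pair gets an integer \emph{price} $\varphi$.
Below, the name of a tip stands for any of its four points.
\begin{itemize}
\item \emph{Inside a cell}, a pair with equal first labels has price $0$.
The other pairs have price $M$, plus the weight of the term (T2) of the cell if it has one and the second labels differ.
\item \emph{Between consecutive cells}, the price is the weighted sum of the terms (T1) for what the two points show.
\item \emph{In a junction}, for $t\in\{0,1\}$ let $v$ be the port selected by $t$, and let $v'$ be the other one of $p,q$.
Then $\varphi(bv)$ is $P_t(b)+P_t(v)$ plus the weighted sum of the terms (T4) for bit $t$, and $\varphi(hv')=P_t(v')$.
Further, $\varphi(bh)=0$ and $\varphi(pq)=M$.
\item \emph{In a link}, $\varphi(as)=\varphi(hs)=0$, $\varphi(ah)=M$, and
\begin{gather*}
\varphi(bs)=P_0(b),\qquad\varphi(ba)=P_1(b),\qquad\varphi(bh)=P_1(b)+1,\\
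\varphi(cs)=P_1(c),\qquad\varphi(ch)=P_0(c),\qquad\varphi(ca)=P_0(c)+1,\\
\varphi(bc)=\tfrac12\bigl(P_0(b)+P_1(b)+P_0(c)+P_1(c)\bigr)+2 .
\end{gather*}
\end{itemize}

The next lemma turns prices into distances.
It is the reason for the nine additional dimensions.

\begin{lemma}\label{lem:realize}
In polynomial time we can compute a number $\delta$ with $2^{-\poly}\le\delta\le\eta$, and move every point by at most $\eta$ to a rational position, such that every relevant pair satisfies
\[
\bigl|\,|uv|-\ell(uv)-\delta\varphi(uv)-\chi(uv)\,\bigr|\le\delta/10 .
\]
Here $\chi(uv)=0$ unless the pair contains a shuttle, in which case it depends only on that shuttle.
\end{lemma}
\begin{proof}
Ignore the pairs $sh$ for the moment.
Order the points cell by cell: first the tips, then the shuttles and outlets, and then the other cells of each wire from both tips toward the apex, with the apex last.
The \emph{earlier partners} of a point $u$ are the earlier points that form a relevant pair with it.
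They consist of at most three points of its own cell and of some other cells.
For a core tip there are at most two other cells, for a shuttle or outlet three, for an apex two, and otherwise at most one.

These cells have distinct colors, which also differ from the color of $u$ if it has one.
The vectors in $\R^3$ from the site of $u$ to their sites are linearly independent.
Indeed, they are two sides of a triangle, three edges of a pyramid, the two roof edges at an apex, or a single vector.
It follows that the vectors $u-v$, for the earlier partners $v$, are linearly independent.
To see this, take a linear dependence and project it to $\R^3$.
This shows that the coefficients of each other cell sum to zero.
The contribution of each cell, including that of $u$, then lies in its own space $U_i$ and must vanish, so all coefficients are zero.
The same block structure shows that the Gram determinant is at least $2^{-\poly}$.

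We can therefore choose, one point after another, vectors $\dot u$ with
\[
\langle u-v,\dot u-\dot v\rangle=\ell(uv)\,\varphi(uv)
\]
for all earlier partners $v$ of $u$.
Each step multiplies the bound on their norms by at most $2^{\poly}$, so all norms are at most some $K=2^{\poly}$.
If every point $u$ moves with velocity $\dot u$, then $|uv|$ changes at rate $\varphi(uv)$.

Now consider a pair $sh$.
Adding to $\dot s$ a multiple of the direction of the axis changes the rates of all pairs between $s$ and the core tips by one common amount.
It changes the rate of $sh$ in the opposite direction, by the full length of the added vector.
So we can make the rate exceed the price by the same number on all pairs containing $s$, and we let $\chi$ be $\delta$ times this number.
The norms remain bounded by $2^{\poly}$, and we enlarge $K$ accordingly.

Move each $u$ to $u+\delta\dot u$.
The second-order error in a relevant distance is $O(\delta^2K^2/\eta)$.
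For a suitable $\delta=2^{-\poly}$ this is at most $\delta/20$, and $\delta K\le\eta/2$.
All real numbers in the construction can be computed to any polynomial number of bits.
Rounding the positions gives the lemma.
\end{proof}

Let $X\subset\R^{12}$ be the resulting point set.
This completes the construction.

\section{Stable assignments}\label{sec:stable}

In this section we fix a stable assignment of the network and show that it encodes a solution of $(S,V)$.

\begin{lemma}\label{lem:bits}
\begin{enumerate}[(a)]
\item All requirements are $0$, and every strong bit is the AND of its inputs.
\item If one of the ports $p,q$ of an OR gate has main bit $1$, then so does the selected port.
\item If a weak bit $z$ is served by $C$ and $z\ne\gamma(C)$, then flipping $z$ would make a requirement in group~\textup{(1)} equal to $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a wire at the port $p$ or $q$ of a control junction $C$.
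The first term containing one of its side bits compares this bit with the previous side bit, or with $\gamma(C)$.
By stability all side bits of the wire are equal, and they equal $\gamma(C)$ if the port is selected.
Side bits of other wires occur in no term.
Hence flipping a main bit has the same effect as the corresponding move.

(a) The requirements of a bit precede all other terms containing it.
If one of them is $1$, flipping the bit to $0$ contradicts stability.
For a strong bit, its wish is the next term that contains it.
So it cannot be $0$ when all its inputs are $1$.

(b) Otherwise the first bit of the outgoing arc is $0$ by (a).
Flipping the bit of the gate then changes only the term of the gate, and decreases it.

(c) Suppose that $z$ is the bit of $C$, or is served through the selected wire.
Then the wish of $z$ is $1$, and flipping $z$ makes it $0$.
The only earlier terms containing $z$ are requirements in group (1), so one of them must increase.

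Now suppose that $z$ is served through the other wire.
If the bit of $C$ is $1$, then $z$ precedes $C$ on the arc or is the source of a positive arc.
By (a), both $z$ and the next bit of the arc are $1$.
If the bit of $C$ is $0$, then $z$ comes after $C$, and by (a) both $z$ and one of its inputs are $0$.
In either case flipping $z$ violates a requirement in group (1).
\end{proof}

\begin{lemma}\label{lem:solution}
The string $x^*$ satisfies $V(S(x^*))\le V(x^*)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bits}(a), $y=S(x^*)$ and $\omega_i=f_i\vee[x^i=y]$, and these values reach the control junctions.
Fix a level $i$.
Call a weak bit of this level \emph{inner} if its control junction receives a bit of $y$, and \emph{outer} otherwise.
The inner bits for $y_j$ form a chain that starts with the source $x^i_j$ and ends with the link of its positive arc.

We first show that $\omega_i=1$.
Otherwise $f_i=0$ and $r^i=0^n$.
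If some outer bit were $1$, the topologically last such bit could be flipped without violating a requirement, contrary to Lemma~\ref{lem:bits}(c).
So all outer bits are $0$.
If $y_j=0$, the same argument shows that the inner bits for $y_j$ are $0$, including $x^i_j$.
If $y_j=1$, then $x^i_j=1$, because its negated arc carries only zeros and cannot block a flip to $1$.
Hence $x^i=y$ and $\omega_i=1$, a contradiction.

Next, the last inner bit for $y_j$ equals $x^i_j$.
For $x^i_j=0$ this follows from the requirements.
Let $x^i_j=1$.
If $y_j=1$, the first $0$ in the chain could be flipped without violating a requirement, so there is none.
If $y_j=0$, the last $1$ in the chain must be required by its successor, so it is the last bit of the chain.

Since $\omega_i=1$, Lemma~\ref{lem:bits}(c) shows that an outer bit is $1$ whenever its inputs are.
Together with parts (a) and (b), this means that the weak circuit computes correctly.
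Thus for every $i$,
\[
f_i=\Phi_i(x^i,f_1,\dots,f_{i-1}),\qquad f_i=1\ \Rightarrow\ r^i=x^i,\qquad f_i=0\ \Rightarrow\ x^i=y .
\]

Let $F$ be the number with binary digits $f_1\dots f_m$.
If $t$ is the last index with $f_t=1$, then $x^*=x^t$, and $\Phi_t$ gives $V_j(x^*)\ge f_j$ for all $j$.
So $V(x^*)\ge F$, which also holds if $F=0$.
Suppose that $V(y)>V(x^*)$, and let $i$ be the first position in which $V(y)$ differs from $F$.
Then $f_i=0$ and $\Phi_i(y,f_1,\dots,f_{i-1})=1$.
But $f_i=0$ implies $x^i=y$, and hence $f_i=1$, a contradiction.
\end{proof}

\section{No local optimum with a broken wire}\label{sec:wires}

This section takes place in $\R^3$, with the sites at their original positions from Section~\ref{sec:skeleton}.
A \emph{wire edge} joins two consecutive nodes of a wire.
We fix a tour $T$ through the sites in which no 2-swap has gain greater than $\varepsilon^7$.

\begin{lemma}\label{lem:wires}
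$T$ contains all wire edges.
\end{lemma}
\begin{proof}
The \emph{lower neighbor} of a node is its neighbor on the wire in the direction away from the apex.
An apex has two lower neighbors and a tip has none.
A node is \emph{bad} if the edge to a lower neighbor is missing from $T$.
A site is \emph{loose} if it is incident with an edge of $T$ that is not a wire edge.

Give a node $v$ outside the kites the \emph{rank} $(|v|,0)$.
Give a node in the kite of wire $j$ the rank $(r_j,\text{its height})$.
Ranks are compared lexicographically, and they increase from the tips toward the apex.
Suppose that there is a bad node, and let $v$ be one of maximum rank.
A loose node is a tip, is bad, or is a lower neighbor of a bad node.
So no loose node has larger rank than $v$.

Let $y$ be a lower neighbor of $v$ with $vy\notin T$.
Then $T$ has an edge $uv$ that is not a wire edge.
Orient $T$ so that $u\to v$, and let $w\to y$ be the edge entering $y$.
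We have $u\ne y$ and $w\ne v$, so these two edges can be swapped.
The site $u$ is loose, and $w$ is loose or is the lower neighbor of $y$.
Let $\beta$ be the angle between $u-y$ and $y-v$.
Since $|uv|\ge|uy|+|vy|\cos\beta$, the gain of the swap is
\begin{equation}\label{eq:gain}
G=|uv|+|wy|-|vy|-|uw|\ \ge\ \Delta(u,y,w)-|vy|\,(1-\cos\beta).
\end{equation}
We write $\theta$ for the angle between $u-y$ and $w-y$.

\medskip\noindent\textbf{Case 1: $v$ is on a leg.}
Rescale so that $|y|=1$, which does not increase any gain.
Call $z\in\{u,w\}$ \emph{own} if it precedes $y$ on the leg, and \emph{foreign} otherwise.
By the choice of $v$ and Observation~\ref{obs:leg}(b), a foreign $z$ has $|zy|\ge\psi$.
We claim that the cosine of the angle between $z-y$ and $-y$ is then at least $\psi/3$.
If $|z|\le|v|=1+\varepsilon$, this cosine is
\[
\frac{1+|zy|^2-|z|^2}{2|zy|}\ \ge\ \frac\psi2-\frac{2\varepsilon}{\psi}\ \ge\ \frac\psi3 .
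\]
If $|z|>|v|$, then the ranks show that $z$ is in the kite of some wire $j$ with $r_j<|v|<R_j$ and that $v$ belongs to a later wire.
So $y$ is within $31^\circ$ of the south pole and $z$ is near the north pole, and the claim holds again.

We now apply Lemma~\ref{lem:detour}(a) and Observation~\ref{obs:leg}(a) to~\eqref{eq:gain}.
\begin{itemize}
\item If $u$ is own, then $\beta=O(\tau)$ and $\theta\le\pi/2+O(\tau)$.
Hence $G=\Omega(\varepsilon)$.
\item If $u$ is foreign and $w$ is own, then $\cos\beta,\cos\theta\ge\psi/4$.
As $|uy|\ge\psi$ and $|wy|\ge\varepsilon(1-\varepsilon)$,
\[
G\ge(1+\psi/4)\,\varepsilon\,\bigl(1-O(\varepsilon/\psi)\bigr)-(1-\psi/4)\,\varepsilon\,\bigl(1+O(\tau)\bigr)=\Omega(\varepsilon\psi).
\]
\item If both are foreign, then $\theta\le\pi-2\psi/3$.
Hence $\Delta(u,y,w)=\Omega(\psi^3)$ and $G\ge\Omega(\psi^3)-3\varepsilon=\Omega(\psi^3)$.
\end{itemize}
In each case $G>\varepsilon^7$, a contradiction.

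\medskip\noindent\textbf{Case 2: $v$ is on the roof of wire $j$.}
Rescale so that $R_j=1$.
Every loose site is now either a node of this kite that is not higher than $v$, or lies in the ball $B$ of radius $r_j\le\varepsilon^7$ around the origin.
If $v$ is not the apex, let $\bar v$ be its mirror image on the other boundary.
Then $T$ contains the path $\Pi$ along the roof from $v$ to $\bar v$.

\smallskip\noindent\emph{Claim. If $v$ is not the apex, then neither $v$ nor $\bar v$ is adjacent in $T$ to a node of height at least $1/4$ on the boundary opposite to it.}
Here the apex does not count as opposite.

\smallskip
By symmetry, suppose that $z\to v$ is such an edge, reorienting $T$ if necessary.
Then $z\ne\bar v$, since $\Pi$ is not spanning, and so $z$ is lower than $\bar v$.
Let $Z$ be the set of nodes on the boundary of $z$ that are higher than $z$ and not higher than $\bar v$.
Follow $T$ from $\bar v$, and let $t\to t'$ be the first edge that leaves $Z$.
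We have $t'\notin\Pi$.
Also $t'\ne z$, as otherwise the tour would close without visiting the tips.
So $tt'$ is not a wire edge, and $t'$ is loose.
It lies below $z$ on the boundary of $z$, or below $v$ on the boundary of $v$, or in $B$.
In the last case replace $t'$ by the origin, which changes the gain below by at most $2\varepsilon^7$.

The points $v,t,z,t'$ occur in this cyclic order on the rhombus.
Hence the segments $zv$ and $tt'$ meet in a point $o$, and the swap of the two edges has gain
\[
|zv|+|tt'|-|zt|-|vt'|=\Delta(z,o,t)+\Delta(v,o,t').
\]
Each of the triangles $tzv$ and $vtt'$ has two vertices on one boundary, at distance $\Omega(\varepsilon)$ from each other, where the origin counts for both boundaries.
By convexity, the line through these two vertices does not cross the long diagonal of the rhombus.
The third vertex is on the other boundary, at distance $\Omega(\varepsilon)$ from that diagonal.
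So both triangles have area $\Omega(\varepsilon^2)$.
Therefore $t$ has distance $\Omega(\varepsilon^2)$ from the line $zv$, and $v$ has distance $\Omega(\varepsilon^2)$ from the line $tt'$.
Moreover $|zo|+|ot'|\ge|zt'|=\Omega(\varepsilon)$.
So one of the triangles $zot$ and $vot'$ has area $\Omega(\varepsilon^3)$.
By Lemma~\ref{lem:detour}(b) the gain is $\Omega(\varepsilon^6)$, and this contradiction proves the claim.

\smallskip
We return to~\eqref{eq:gain}.
In the rest of the proof, hidden constants do not depend on $\alpha$.
If $v$ is not the apex, then by the claim $u$ lies below $y$ on the same boundary, or has height less than $1/4$, or lies in $B$.
If $v$ is the apex, then $u$ is lower than both of its lower neighbors.
In all these cases $u-y$ makes an angle $O(\alpha)$ with the downward direction, and so does $y-v$.
Thus $|vy|(1-\cos\beta)=O(\alpha^2\varepsilon)$.

We have $w\ne v$, and $w\ne\bar v$ by the claim.
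So $w$ is not higher than $y$, and $\theta\le\pi/2+O(\alpha)$.
Since $|uy|,|wy|=\Omega(\alpha\varepsilon)$, Lemma~\ref{lem:detour}(a) gives $\Delta(u,y,w)=\Omega(\alpha\varepsilon)$.
We fix $\alpha$ so small that $G=\Omega(\alpha\varepsilon)$.
This is again a contradiction.
\end{proof}

Every tip now has exactly one edge of $T$ that is not a wire edge.
We give the tip the type \emph{out} if $T$ leaves it along this edge, and \emph{in} otherwise.
The next lemma shows that the outlet acts as a fourth end of the core.

\begin{lemma}\label{lem:outlet}
In each gadget, the outlet $h$ is joined in $T$ to exactly one other site of the core.
Apart from wire edges, no core site other than $h$ has an edge to a site outside the core.
Give $h$ the type out if its edge within the core starts at $h$, and in otherwise.
Then $h$ and $g$ have the same type.
\end{lemma}
\begin{proof}
We disregard wire edges, so that all edges join gadget sites.
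Let $C_1$ be the core without $h$, let $C_2=C_1\cup\{h\}$, and let $C_3=C_2\cup\{g\}$.
These sets lie within distance $2\sigma_1$, $\sigma_2$, and $\sigma_3$ of the center.
The gadget sites outside them have distance at least $\sigma_2$, $\sigma_3$, and $\lambda$ from the center, respectively.
We have $\sigma_1\ll\sigma_2^3$, $\sigma_2\ll\sigma_3^3$, and $\sigma_3\ll\lambda^3$.
By Lemma~\ref{lem:detour}(c) and Observation~\ref{obs:cluster}, at most one edge enters and at most one edge leaves each $C_i$.

Tips have degree one, while outlets and shuttles have degree two.
By parity, exactly one edge crosses the boundary of $C_1$, and exactly one crosses the boundary of $C_2$.
As $h$ has degree two, both are incident with $h$.
This proves the first two statements.

Suppose that $h$ has type out, so that its second edge enters $h$.
If this edge comes from $g$, then $g$ has type out.
Otherwise it enters $C_3$.
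The edge of $g$ then also crosses the boundary of $C_3$ and must leave it, so $g$ again has type out.
The other case is symmetric.
\end{proof}

\section{From tours to assignments}\label{sec:tours}

We now fix a tour of $X$ in which every 2-swap has gain less than $\delta/2$.

\begin{lemma}\label{lem:contract}
The tour visits the points of each cell consecutively.
The resulting tour through the sites satisfies Lemmas~\ref{lem:wires} and~\ref{lem:outlet}.
\end{lemma}
\begin{proof}
If a cell is not visited consecutively, then two edges leave it.
By~\eqref{eq:general} and Observation~\ref{obs:cluster}, their swap has gain at least $\zeta-O(\eta)>\delta$.
This proves the first statement.
Every point is within $O(\varepsilon^8)$ of the original position of its site.
So every 2-swap in the tour through the sites has gain at most $\delta/2+O(\varepsilon^8)\le\varepsilon^7$.
\end{proof}

From now on we use only two kinds of 2-swaps.
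The first swaps two edges of a core, each joining different sites, that have no site in common.
The second reverses a subpath of a cell on a wire between two ports.
Both involve only relevant pairs.
By Observation~\ref{obs:neutral} they preserve the total base length, and they also preserve the sum of $\chi$.
If such a swap lowered the total price, it would have gain at least $\delta-4\delta/10$ by Lemma~\ref{lem:realize}.
Hence
\begin{equation}\label{eq:price}
\text{no swap of these two kinds lowers the total price.}
\end{equation}

By Lemma~\ref{lem:outlet}, the tour joins the four \emph{ends} of a core, namely the core tips and $h$, in two pairs.
In a link, one of the two connections passes through the shuttle.
Each connection joins ends of different types.
Let $\mathcal P^*$ be the pairing that joins ends of equal type.
It differs from the current pairing, and swapping one edge of each connection produces $\mathcal P^*$.
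In a link we may choose either edge at the shuttle, and thus put the shuttle on either connection of $\mathcal P^*$.

In a link, let $E_t=P_t(b)+P_t(c)$, evaluated at the points of $b$ and $c$ that face the gadget.
There are six possible patterns, with the following prices.
\[
\begin{array}{c|cc|cc}
\text{pairing}&\text{pattern}&\text{price}&\text{pattern}&\text{price}\\\hline
\{ab,hc\}&asb,\ hc&E_0&ab,\ hsc&E_1\\
\{hb,ac\}&hsb,\ ac&E_0+1&hb,\ asc&E_1+1\\
\{ah,bc\}&ash,\ bc&\frac12(E_0+E_1)+2&ah,\ bsc&\ge M
\end{array}
\]
In the first two rows, we define the bit of the link to be $0$ in the left pattern and $1$ in the right pattern.

\begin{lemma}\label{lem:link}
In every link, $a$ and $b$ have different types, the pattern is in one of the first two rows, and the bit $t$ satisfies $E_t\le E_{1-t}$.
\end{lemma}
\begin{proof}
Let $E=\min\{E_0,E_1\}$.
By~\eqref{eq:price}, the current price is at most both prices in the row of $\mathcal P^*$, and the current pattern is in another row.
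All prices outside the first row exceed $E$.
So $\mathcal P^*$ is not the first row, which means that $a$ and $b$ have different types.

If $\mathcal P^*$ is the second row, then the current price is at most $E+1$.
So the pattern is in the first row, and $E_t\le E+1$.
If $\mathcal P^*$ is the third row, then the pattern is in one of the first two rows, and $E_t\le\frac12(E_0+E_1)+2$.
In both cases $E_t\le E_{1-t}+4$.
The lemma follows because $E_0$ and $E_1$ are multiples of $8$.
\end{proof}

\begin{lemma}\label{lem:assignment}
The tour defines a stable assignment of the network.
\end{lemma}
\begin{proof}
\emph{Junctions.}
The pairing $\{bh,pq\}$ has price $M$, which is more than the price of either other pairing.
By~\eqref{eq:price} it does not occur.
We define the bit of the junction to be $1$ for the pairing $\{bp,hq\}$ and $0$ for $\{bq,hp\}$.

The types of the tips form a typing.
Indeed, (O1) holds because the tour traverses each wire from one tip to the other, (O2) holds by Lemma~\ref{lem:outlet}, and (O3) holds by Lemma~\ref{lem:link}.
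By Lemma~\ref{lem:tied}, $p$ and $q$ have different types.
So $\mathcal P^*\ne\{bh,pq\}$, and $\mathcal P^*$ is the pairing for the other value of the bit.
The price of each of these two pairings is the weighted sum of the terms (T3) and (T4) of the junction.
By~\eqref{eq:price}, flipping the bit does not lower the penalty.

\emph{Links.}
The bit of a link occurs only in the terms that make up $E_t$.
By Lemma~\ref{lem:link}, flipping it does not lower the penalty.

\emph{Cells.}
Consider a cell on a wire between two ports, and read the first labels of its points from left to right.
If they have the form $ijij$, then reversing the middle two points removes two pairs of price at least $M$ and adds two of price $0$.
If they have the form $ijji$, then reversing the last three points replaces a pair of price at least $M$ by one of price $0$.
It also changes the price of one outside edge, by less than $M$.
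Both cases contradict~\eqref{eq:price}.
So the cell is traversed as
\[
(\mu,\kappa),\quad(\mu,1-\kappa),\quad(1-\mu,1-\kappa'),\quad(1-\mu,\kappa').
\]
We give it the main bit $\mu$, the left side bit $\kappa$, and the right side bit $\kappa'$.
These are the values that its end points show.

Reversing the first two points flips $\kappa$, and reversing the last two flips $\kappa'$.
Reversing all four flips $\mu$ and exchanges $\kappa$ and $\kappa'$.
By the definition of the prices, each of these swaps changes the total price by exactly the change in the penalty.
So by~\eqref{eq:price} no move at this cell lowers the penalty.
The bits on all other wires occur in no term, and we set them to $0$.

Hence no move lowers the penalty, and the assignment is stable.
\end{proof}

\section{\pls-completeness for $k\ge2$}\label{sec:complete}

\begin{theorem}\label{thm:reduction}
Given an instance of \lopt, we can compute in polynomial time a set of points in $\Z^{12}$ with the following property.
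From any tour in which every 2-swap has gain less than $5$, a solution of the instance can be computed in polynomial time.
\end{theorem}
\begin{proof}
Construct $X$ as in Section~\ref{sec:reduction}.
Scale it so that all coordinates are integers and $\delta$ becomes at least $10$.
The number of points and the number of bits per coordinate are polynomial.
By Lemma~\ref{lem:assignment}, a tour as in the statement defines a stable assignment.
We read the bits $f_i$ and $r^i_j$ from the pairings in their junctions and output $x^*$.
By Lemma~\ref{lem:solution}, this is a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Membership in \pls{} was shown in Section~\ref{sec:prelim}.
For hardness, use the point set of Theorem~\ref{thm:reduction}, padded with zero coordinates if $d>12$.
A $k$-optimal tour has no improving 2-swap, so it yields a solution of the \lopt{} instance.
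Tours that do not define an assignment are mapped to an arbitrary string.

Rounding all distances up, or all to the nearest integer, changes the gain of a 2-swap by at most $2$.
So the same reduction works for rounded distances.
Rounding up preserves the triangle inequality, which gives the result for the metric TSP with integer weights.
\end{proof}

\section{Concluding remark}

We have shown that Euclidean TSP/$k$-Opt is \pls-complete for all $k\ge2$ in every fixed dimension $d\ge12$.
Our proof does not settle the following questions.
\begin{itemize}
\item Is 2-Opt \pls-complete in $\R^3$, or in the plane?
The skeleton and all of Section~\ref{sec:wires} are three-dimensional.
The other nine dimensions only serve to realize the prices, so a more economical cell may reach $\R^3$.
The plane seems to need a different idea, because a 2-optimal planar tour in general position cannot cross itself, whereas our wires must pass over one another.
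\item Is there a tight \pls-reduction to 2-Opt in fixed dimension?
We analyze only the local optima of our instances, and not the improving sequences that lead to them.
\end{itemize}

\end{document}
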